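# Calogero–Painlevé Diffusions for the Spiked Edge and the Cusp of β-Ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the distribution function of each eigenvalue of the Gaussian β-ensemble with an arbitrary external source satisfies multi-particle Schrödinger equations of Calogero–Painlevé type in the source variables. We use them to compute the limiting laws at two kinds of critical points, for every β > 0. At an edge with any number of spikes, the laws solve the boundary value problem of Bloemendal and Virág; for two or more spikes this was known only for β = 1, 2, 4. At a cusp, they are the probabilities that an explicit diffusion with cubic drift escapes to +∞. This is a counterpart, in the Pearcey regime, of the Riccati description of the Tracy–Widom laws.

*2020 Mathematics Subject Classification:* 60B20; 60J60; 81R12

## 1 Introduction

The local statistics of β-ensembles are described, for all β > 0, by diffusions. This was discovered by Ramírez, Rider and Virág [24] at the soft edge, and by Killip and Stoiciu [18] and Valkó and Virág [29] in the bulk. The derivations start from sparse matrix models. Comparable models are not available for general β when the ensemble has an external source of rank larger than one, and this has left two problems open.

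The first concerns the spiked edge, whose phase transition was found for β = 2 in [3, 23]. Bloemendal and Virág treated one spike for all β in [6], and $r$ spikes for β = 1, 2, 4 in [7]. Their limiting laws are characterized by a boundary value problem for the equation
$$
r\,\partial_y f+\sum_{\rho=1}^r\Big(\frac2\beta\,\partial_{w_\rho}^2+(y-w_\rho^2)\,\partial_{w_\rho}\Big)f+2\sum_{\rho<\nu}\frac{\partial_{w_\rho}f-\partial_{w_\nu}f}{w_\rho-w_\nu}=0. \tag{1.1}
$$
They observed that β enters only as a parameter, with some care needed for β < 1, and asked for multi-spiked models for general β. A candidate is the ensemble with a source studied by Desrosiers [14] and Forrester [17]. Desrosiers and Liu [15] computed edge limits of its averaged characteristic polynomials. Recently Landon and Stojimirovic [19] constructed spiked limits by iterating secular equations on the Airy$_\beta$ process, a construction that makes sense for all β. To our knowledge, the link with (1.1) has not been established for $r\ge2$ outside the classical values of β.

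The second problem concerns the cusp, where two bands of the spectrum meet. For β = 2 the limit is the Pearcey process [5, 8, 28], whose gap probabilities satisfy nonlinear PDEs [2]. For β = 1, Cipolloni, Erdős, Krüger and Schröder [12] proved that a universal limit exists, and pointed out that it was not known explicitly. We know of no description of the cusp by a finite-dimensional diffusion, for any β.

Our approach comes from quantum Painlevé theory. Extending work of Nagoya [22], Mobasheramini and Bertola [20] showed, by integration by parts, that β-integrals with several inserted particles solve the multi-particle quantum Calogero–Painlevé equations. Up to a rescaling of the variables, (1.1) is their second equation, with $\hbar=2/\beta$ and no zeroth-order term. For $r=1$ the connection with quantum Painlevé II was developed by Rumanov [26].

We apply this idea to a different β-integral, the distribution function of one eigenvalue, with the sources as the particles. We obtain one exact equation for each source. Each equation is the backward equation of a flow of the sources, along which the distribution function is a martingale. At an edge, the limit of these flows identifies the eigenvalue laws with the solutions of (1.1), for all β and $r$ (Theorem 3.6).

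At a cusp the same flows lead, in the simplest case, to
$$
dW=\frac{2}{\sqrt\beta}\,dB+\Big(y+\int_0^sW(v)\,dv+(\tau+2s)W-W^3\Big)ds .
$$
This process tends to $+\infty$ or to $-\infty$. When it starts from $+\infty$, the probability of the first alternative is the limiting probability that the lowest eigenvalue of the upper band exceeds $-y$, in microscopic units. Theorem 3.8 gives the law of every eigenvalue near the cusp, for all β.

## 2 Schrödinger equations in the source variables

Throughout, $\theta=\beta/2>0$. Constants may depend on β and on the number of spikes.

**Definition 2.1.** Let $b\in\mathbb R^n$ and $T>0$. The *Gaussian β-ensemble with source $b$* is the law at time $T$ of the solution $\lambda_1\le\dots\le\lambda_n$ of
$$
d\lambda_i=\theta^{-1/2}dB_i+\sum_{l\ne i}\frac{ds}{\lambda_i-\lambda_l}, \tag{2.1}
$$
started from the increasing rearrangement of $b$. We set $\lambda_k=-\infty$ for $k\le0$ and $\lambda_k=+\infty$ for $k>n$.

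Equation (2.1) has a unique strong solution for all β > 0 [11]. For β = 1, 2, 4 it gives the spectrum of $\operatorname{diag}(b)$ plus a Gaussian orthogonal, unitary or symplectic matrix.

**Integral representation.** Let $s_{il}$ exchange $x_i$ and $x_l$, and let $\Delta$ be the Vandermonde determinant. We use the following facts [4, 13, 25]. The Dunkl operators
$$
D_i=\partial_{x_i}+\theta\sum_{l\ne i}\frac{1-s_{il}}{x_i-x_l}
$$
commute, and they are antisymmetric for the weight $|\Delta(x)|^\beta$. The Dunkl kernel $\mathcal K(x,z)=\mathcal K(z,x)$ is entire. It satisfies $D_i^x\mathcal K=z_i\mathcal K$, and $|\partial_z^\alpha\mathcal K|\le|x|^{|\alpha|}e^{|x||z|}$ for real arguments. For bounded symmetric $u$,
$$
\mathbb E\,u(\lambda)=\int_{\mathbb R^n}u(\lambda)\,p(b,\lambda)\,|\Delta(\lambda)|^\beta d\lambda,\qquad
p(b,\lambda)=c_T\,e^{-\theta(|b|^2+|\lambda|^2)/(2T)}\,\mathcal K(\theta b/T,\lambda). \tag{2.2}
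$$

**Theorem 2.2.** *For every $k$ and $t$, the function $F(b)=\mathbb P(\lambda_k>t)$ is smooth and symmetric. For each $i$ it satisfies*
$$
H_iF:=\frac1\theta\,\partial_{b_i}^2F+\sum_{l\ne i}\frac{\partial_{b_i}F-\partial_{b_l}F}{b_i-b_l}+\frac{b_i-t}{T}\,\partial_{b_i}F=0. \tag{2.3}
$$

*Proof.* By taking coefficients in $\xi$, it suffices to treat $F=\mathbb E\,u(\lambda)$ with $u=\prod_l(\mathbf 1_{\lambda_l>t}+\xi\mathbf 1_{\lambda_l\le t})$. Smoothness and symmetry follow from (2.2).

Smooth each factor of $u$ on the scale $\delta$, and call the product $u_\delta$. It is symmetric, so $(\lambda_i-t)D_iu_\delta=(\lambda_i-t)\partial_iu_\delta$. This function is uniformly bounded and tends to zero almost everywhere as $\delta\to0$. Integration by parts therefore gives
$$
\int u\;D_i^\lambda\big((\lambda_i-t)p\big)\,|\Delta|^\beta d\lambda=0 .
$$
From (2.2) we have
$$
D_i^\lambda p=-D_i^bp,\qquad (\lambda_i-t)p=\Big(\frac T\theta D_i^b+b_i-t\Big)p .
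$$
Operators in $b$ commute with operators in $\lambda$, so $\big(\frac T\theta D_i^b+b_i-t\big)D_i^bF=0$. Since $F$ is symmetric, $D_iF=\partial_iF$ and $s_{il}\partial_iF=\partial_lF$. This gives (2.3). ∎

**Example 2.3.** Take $T=1$ and a source consisting of $z_1,\dots,z_r$ and $n$ zeros. By translation invariance, the derivatives in the zero sources add up to $-\partial_tF-\sum_\rho\partial_{z_\rho}F$. The equation $\sum_\rho z_\rho H_\rho F=0$ becomes
$$
r\,\partial_tF+\sum_\rho\Big(\frac{z_\rho}\theta\partial_{z_\rho}^2+(z_\rho^2-tz_\rho+n+1)\partial_{z_\rho}\Big)F+\sum_{\rho\ne\nu}\frac{z_\rho\partial_{z_\rho}-z_\nu\partial_{z_\nu}}{z_\rho-z_\nu}F=0 .
$$
After an imaginary rescaling of $z$ and $t$, this is the fourth equation of [20], with $\hbar=1/\theta$ and no zeroth-order term.

**Two properties of the ensemble.** The next two lemmas are proved in the appendix. The first is a consequence of the recursive construction in [17].

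**Lemma 2.4.** *The probability $\mathbb P(\lambda_k>t)$ is nondecreasing in each source. If $\lambda'$ is the ensemble with one additional source, there is a coupling in which $\lambda_k'\le\lambda_k\le\lambda'_{k+1}$ for all $k$.*

The second detects a gap in the spectrum by means of the function
$$
V_b(z)=\frac{z-t}{T}+\sum_i\frac1{z-b_i}.
$$

**Lemma 2.5.** *Let $z\in\mathbb R$ differ from all the sources, and let exactly $k$ sources lie below it. Suppose that*
$$
V_b'(z)\ge K\ge2,\qquad \Big|\sum_i(z-b_i)^{-3}\Big|\le C,\qquad \sum_i(z-b_i)^{-4}\le C .
$$
*If $V_b(z)\ge2$, then $\mathbb P(\lambda_{k+1}>t)\ge1-C'/K$. If $V_b(z)\le-2$, then $\mathbb P(\lambda_k>t)\le C'/K$. The constant $C'$ depends only on $C$ and β.*

### 2.1 Flows of the source

Fix a set $\mathcal A$ of indices, called *active*, and put $c_{il}=\mathbf 1_{i\in\mathcal A}+\mathbf 1_{l\in\mathcal A}$. The other indices are *passive*. The operator $\sum_{i\in\mathcal A}H_i$ generates the flow
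$$
db_i=\mathbf 1_{i\in\mathcal A}\Big(\sqrt{2/\theta}\,dB_i+\frac{b_i-t}{T}\,ds\Big)+\sum_{l\ne i}\frac{c_{il}\,ds}{b_i-b_l}, \tag{2.4}
$$
in which $T$ and $t$ stay fixed.

The interaction is minus the gradient of the convex function $-\sum_{i<l}c_{il}\log|b_i-b_l|$, on the cone where the interacting pairs keep their initial order. Cépa [10] proved that an equation with constant noise matrix, whose drift is a Lipschitz field minus the subdifferential of a convex function, has a unique strong solution from every point of the closed domain.

That solution could contain a reflection term normal to the boundary. The term vanishes, by the argument of [11]. Let $Z\ge0$ be the gap of an interacting pair. Its quadratic variation is a positive multiple of time, so it spends zero time at $0$. Pairing the singular drift with a vector inside the cone shows that $\int ds/Z$ is locally finite. By the occupation formula, $Z$ has no local time at $0$, and hence $\mathbf 1_{Z=0}\,dZ=0$. The reflection term is thus orthogonal to the normals of the faces being visited. It also lies in their span, so it is zero.

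Itô's formula and Theorem 2.2 now show that **$F(b(s))$ is a bounded martingale along each flow (2.4).**

## 3 Scaling limits at the edge and at the cusp

**Definition 3.1.** A *configuration of rank $r$* consists of $T$, $t$ and a source $b=(a,w)$. The *background* $a$ has nonzero entries, $n_-$ of which are negative. The *spikes* $w_1\le\dots\le w_r$ lie between the negative and the positive background entries. We put
$$
d=\min_i|a_i|,\qquad S_m=\sum_ia_i^{-m},\qquad y=-\frac tT-S_1,\qquad \tau=\frac1T-S_2,
$$
and $F_j=\mathbb P(\lambda_{n_-+j}>t)$ for $j\in\mathbb Z$.

Near the origin, $V_a(z)=y+\tau z-S_3z^2-S_4z^3-\cdots$. Table 1 defines the two regimes. As the *defect* $\varepsilon$ tends to zero, $V_a-V$ tends to zero locally uniformly in $\mathbb C$, because $|S_m|\le S_4d^{4-m}$ for $m\ge4$.

**Table 1.** The two regimes. The last column is used in (3.2).

| | defect $\varepsilon$ | parameters $p$ | $V(z)$ | motion of the parameters |
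|---|---|---|---|---|
| edge | $d^{-1}+\lvert\tau\rvert+\lvert S_3-1\rvert+S_4$ | $(w,y)$ | $y-z^2$ | $dy=\#\mathcal A\,ds$ |
| cusp | $d^{-1}+\lvert S_3\rvert+\lvert S_4-1\rvert$ | $(w,y,\tau)$ | $y+\tau z-z^3$ | $dy=\sum_{\mathcal A}W_\rho\,ds$, $\ d\tau=2\,\#\mathcal A\,ds$ |

**Example 3.2.** For the edge, take $n$ background sources at $n^{1/3}$, with $T=n^{-1/3}$ and $t=-n^{1/3}-n^{-1/3}y$. The map $\lambda\mapsto\sqrt n-n^{1/6}\lambda$ turns this into the ensemble with $T=1$ whose nonzero sources are $\sqrt n-n^{1/6}w_\rho$. Then $F_j$ is the probability that its $j$-th largest eigenvalue is below $2\sqrt n+n^{-1/6}y$. This is the scaling of [7].

For the cusp, take $n/2$ background sources at each of $\pm n^{1/4}$, with $T=1/(\sqrt n+\tau)$ and $t=-Ty$. Then $F_j=\mathbb P(\lambda_{n/2+j}/T>-y)$. For β = 1 and $r=0$ this is, up to scale, the reference ensemble of [12].

We say that *$F_j$ converges to $f_j$ in rank $r$* if $F_j\to f_j(p)$ along every sequence of configurations of rank $r$ whose defects tend to $0$ and whose parameters tend to $p$. By Example 3.2 every $p$ occurs. A diagonal argument then shows that $f_j$ is continuous, and that the convergence as $\varepsilon\to0$ is uniform on compact sets of parameters. Distances between parameters are measured in the maximum norm.

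**The limit flows.** We take $\mathcal A$ to be a single spike or the set of all spikes, and write $W_\rho$ for the moving spikes. Passive sources lying on the same side of the active ones obey the same ordinary differential equation, and keep their order. The background moves away from the origin, so $d$ increases. Put
$$
q_\rho=\sum_i\frac{a_i^{-4}}{1-W_\rho/a_i}>0 .
$$
Since $da_i=\sum_{\mathcal A}ds/(a_i-W_\rho)$, we have the exact relations
$$
\begin{gathered}
V_a(W_\rho)=y+\tau W_\rho-S_3W_\rho^2-q_\rho W_\rho^3,\qquad dy=\sum_{\mathcal A}(S_3+q_\rho W_\rho)\,ds,\\
d\tau=2\sum_{\mathcal A}q_\rho\,ds,\qquad |dS_3|\le\frac{3}{2d}\,d\tau,\qquad 0\le-dS_4\le\frac2{d^2}\,d\tau .
\end{gathered} \tag{3.1}
$$
The *limit flow* is obtained by setting $(S_3,q_\rho)=(1,0)$ at the edge and $(S_3,q_\rho)=(0,1)$ at the cusp:
$$
dW_\rho=\mathbf 1_{\rho\in\mathcal A}\Big(\frac2{\sqrt\beta}\,dB_\rho+V(W_\rho)\,ds\Big)+\sum_{\nu\ne\rho}\frac{c_{\rho\nu}\,ds}{W_\rho-W_\nu}, \tag{3.2}
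$$
with $y$ and $\tau$ moving as in Table 1. By Section 2.1 and truncation of the drift, it exists up to an explosion time $\zeta$. At the cusp, Itô's formula for $y^2+\sum W_\rho^2$ shows that $\zeta=\infty$. At the edge, Itô's formula for $\sum(W_\rho^+)^2$ shows that the spikes are bounded above on finite time intervals. Thus $\zeta$ is the limit of the hitting times of $-L$ by $W_1$.

We call a bounded continuous function $f$ *harmonic* for a limit flow if $f(p(0))=\mathbb E f(p(\sigma))$ for every starting point and every bounded stopping time $\sigma<\zeta$.

**Lemma 3.3.** *Consider configurations whose defects tend to $0$ and whose parameters converge. Drive their flows and the limit flow by the same Brownian motions. Almost surely, uniformly on compact subsets of $[0,\zeta)$, the defects tend to $0$ and the parameters tend to those of the limit flow. Consequently, if $F_j$ converges, then $f_j$ is harmonic for each limit flow.*

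*Proof.* Work on a bounded time interval, and stop when a spike leaves $[-M,M]$. Then $q_\rho=S_4(1+O(M/d))$, and $S_4$ is nonincreasing. By (3.1) the defect tends to $0$ uniformly, and the parameters solve the limit equations up to drift errors that are uniformly $o(1)$.

In the difference of the two solutions the noise cancels. By convexity, the interaction contributes a nonpositive term to the derivative of their squared Euclidean distance. Gronwall's lemma gives the convergence up to the stopping time, and we let $M\to\infty$. The last assertion follows from the martingale property and bounded convergence. ∎

**Bringing in a source from infinity.** The next two statements allow us to lower the rank.

**Lemma 3.4.** *Consider the flow of a configuration of rank $r+1$ with defect $\varepsilon\le1/L$, or a limit flow of rank $r+1$. Let the top spike $W$ be the only active one, with $W(0)\ge L$. Suppose that the other parameters $p$ initially satisfy $|w_\rho|\le C$, $|\tau|\le C$ and $y\le C$.*

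*If $L\ge L_0(C)$, there is a stopping time $\sigma\le1$ such that $\mathbb P(W(\sigma)\ne L)\le2L^{-1/2}$. Up to time $\sigma$ we have $W\ge L$, the parameters $p$ move by at most $L^{-1/2}$, and the defect remains $O(\varepsilon)$.*

*Proof.* Put $Q=S_3+qW$, so that $dy=Q\,ds$ and $V_a(W)=y+\tau W-QW^2$. Let $\sigma$ be the first time at which $W=L$ or $\int Q\,ds=L^{-1/2}$.

As long as $\int q\,ds\le1$, the sums $S_3$ and $S_4$ change by $O(1/d)$. At the edge this gives $Q\ge\frac12+qW$. At the cusp it gives $|S_3|\le1$ and
$$
qW\ge \frac{S_4W}{1+W/d}\ge \frac L4 .
$$
In both cases $Q\ge(1+qL)/2$. Hence $s+L\int q\,ds\le2L^{-1/2}$, and these estimates remain valid up to $\sigma$. This bounds $\sigma$ and the displacement of $p$, and also the defect at the cusp. At the edge we have $q\le2S_4$ if $W\le d/2$, and $q\le2Q/d$ otherwise, so $\tau$ too changes by $O(\varepsilon)$.

For large $L$, the drift of $W$ is at most $-QW^2/2$ before $\sigma$. The drift of $1/W$ is therefore at least $Q/2$. Thus $\mathbb E\int_0^\sigma Q\,ds\le2/L$, and Markov's inequality finishes the proof. ∎

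**Lemma 3.5.** *If $F_j$ converges in rank $r+1$, then it converges in rank $r$. Writing $f_j(p,L)$ for the limit with an additional top spike at $L$, we have $f_j(p)=\lim_{L\to\infty}f_j(p,L)$. If $|w_\rho|<C$, $|\tau|<C$, $y<C$ and $L\ge L_0(C)$, then*
$$
f_j(p)\le\sup_{|p'-p|\le2L^{-1/2}}f_j(p',L)+2L^{-1/2}. \tag{3.3}
$$

*Proof.* For small defect there is a positive background source. Indeed $S_3>0$ at the edge, while at the cusp its absence would give $|S_3|\ge dS_4$. Declare the smallest one to be a spike. This changes the defect and $p$ by $O(1/d)$.

Moving this spike down to $L$ gives $\liminf F_j\ge f_j(p,L)$, by Lemma 2.4. Running its flow and applying Lemma 3.4 instead shows that $\limsup F_j$ is at most the right side of (3.3). Since $f_j(p,L)$ is nondecreasing in $L$, it remains to show that
$$
f_j(p',L)-f_j(p,L)\to0\qquad\text{as }L\to\infty,\ p'\to p. \tag{3.4}
$$

Run the limit flows from $(p,L)$ and $(p',L)$ with the same noise, and write $\delta$ for differences. At the edge, $\delta W\,\delta(-W^2)\le0$ while $W,W'\ge0$. At the cusp,
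$$
\delta W\,\delta(\tau W-W^3)\le\tau(\delta W)^2+\delta\tau\,W'\delta W-\tfrac34(W'\delta W)^2\le\tau(\delta W)^2+\tfrac13(\delta\tau)^2 .
$$
Stop both flows at the time given by Lemma 3.4 for the first flow and a fixed large level $L_1\le L$. By Gronwall's lemma their distance is then $O(|p-p'|)$, uniformly in $L$. With probability at least $1-2L_1^{-1/2}$, the first flow ends in a compact set independent of $L$. As $f_j$ is harmonic and continuous, the upper limit of the absolute difference in (3.4) is at most $2L_1^{-1/2}$. Let $L_1\to\infty$. ∎

### 3.1 The spiked edge

When all spikes are active, (3.2) is the diffusion of [7], and its generator is the operator in (1.1). By Itô's formula, every bounded symmetric classical solution of (1.1) is harmonic for it. For β < 1 the particles collide, and harmonicity also specifies the behavior at collisions.

**Theorem 3.6.** *Let β > 0. At the edge, $F_j$ converges in every rank $r\ge0$ to a function $f_j(w;y)$. It vanishes for $j\le0$. For $j\ge1$ it is a distribution function in $y$, and has the following properties.*

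1. *It extends continuously to $w\in[-\infty,\infty]^r$. The ranks are related by*
$$
f_j(w',+\infty;y)=f_j(w';y),\qquad f_j(-\infty,w';y)=f_{j-1}(w';y).
$$
2. *For $r\ge1$, it is the unique bounded function, continuous on this extended domain, that is harmonic for the diffusion with generator (1.1) and satisfies the Bloemendal–Virág conditions*
$$
f_j\to1\ \text{ as }y\to\infty\text{ with }w\text{ bounded below},\qquad f_j(-\infty,w';y)=f_{j-1}(w',+\infty;y).
$$
*In particular, $f_1$ is the probability that this diffusion never explodes.*
3. *Where the $w_\rho$ are distinct, it is smooth and satisfies the following $r$ equations, whose sum is (1.1):*
$$
\partial_yf_j+\frac2\beta\,\partial_{w_\rho}^2f_j+(y-w_\rho^2)\,\partial_{w_\rho}f_j+\sum_{\nu\ne\rho}\frac{\partial_{w_\rho}f_j-\partial_{w_\nu}f_j}{w_\rho-w_\nu}=0 .
$$

We first determine the long-time behavior of the flow.

**Lemma 3.7.** *In a limit flow at the edge with $W_1$ active, almost surely either $\zeta<\infty$ or $W_1\ge0$ at arbitrarily large times.*

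*Proof.* Start from any state with $y=\alpha^2$, where $\alpha$ is large. By the Markov property and Lévy's zero–one law, it suffices to bound from below, uniformly, the probability of exploding or reaching $W_1\ge0$. Put $Z_\rho=W_\rho+\alpha$, so that
$$
V(W_\rho)=\#\mathcal A\,s+Z_\rho(2\alpha-Z_\rho).
$$

Let $\Phi=\sum_\rho e^{-\sqrt\alpha Z_\rho}$. While $Z_1\ge0$, its drift is at most
$$
C\alpha\,e^{-\sqrt\alpha Z_1}-\sqrt\alpha\sum_{\mathcal A}Z_\rho(2\alpha-Z_\rho)e^{-\sqrt\alpha Z_\rho},
$$
where the first term bounds the Itô correction and the interactions. Consider the region $(C+1)\alpha^{-1/2}\le Z_1\le\alpha$. There the term $\rho=1$ contributes at most $-(C+1)\alpha e^{-\sqrt\alpha Z_1}$. Any other term contributes a positive amount only if $Z_\rho>2\alpha$, and then at most $e^{-\alpha^{3/2}}$. The drift is thus at most $-(\alpha-r)e^{-\alpha^{3/2}}$, so the region is left in finite time.

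Put $A=C+1+\log(2r)$. If $A\alpha^{-1/2}\le Z_1(0)\le\alpha$, optional stopping shows that the exit occurs at $Z_1=\alpha$, that is at $W_1=0$, with probability at least $1/2$. If $Z_1(0)\ge\alpha$ there is nothing to prove.

Suppose finally that $Z_1(0)\le A\alpha^{-1/2}$. The interactions push $W_1$ down, so before explosion
$$
e^{-2\alpha s}Z_1(s)\le\frac A{\sqrt\alpha}+\frac r{4\alpha^2}+\sqrt{2/\theta}\int_0^se^{-2\alpha v}dB_1(v).
$$
The last term converges to a Gaussian variable of variance $1/(2\theta\alpha)$. The right side therefore has a negative limit with probability bounded below. On this event, if there were no explosion, $W_1$ would tend to $-\infty$ at least exponentially fast. The positive process $-1/W_1$ would then eventually have drift at most $-1/4$ and a convergent martingale part, which is impossible. ∎

*Proof of Theorem 3.6.* **Two estimates.** Delete the spikes and apply Lemma 2.5 at $z=-L$, where $V=y-L^2$ and $V'=2L$. Using Lemma 2.4 and letting $L\to\infty$, we obtain $F_j\to0$ for $j\le0$.

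Next let $y$ be large and $w_1\ge-\sqrt y/4$. Lemma 2.5 at $z=-\sqrt y/2$ gives
$$
\liminf F_j\ge\liminf F_1\ge1-Cy^{-1/2},\qquad j\ge1. \tag{3.5}
$$

**Convergence.** Suppose that $F_{j-1}$ converges in every rank. Let $r\ge1$, and let $W_1$ be the only active spike. The other spikes increase, and on $\{\zeta<\infty\}$ they have finite limits at $\zeta$. We claim that
$$
F_j\to\mathbb P(\zeta=\infty)+\mathbb E\big[f_{j-1}(W_2(\zeta),\dots,W_r(\zeta);y+\zeta);\ \zeta<\infty\big]. \tag{3.6}
$$
In the limit flow, let $\sigma_L$ be the hitting time of $-L$ by $W_1$, and let $\eta_K$ be the first time $s\ge K$ with $W_1\ge0$. Stop the martingale $F_j$ at $\sigma_L\wedge\eta_K\wedge K'$. Pass to the limit along the configurations by Lemma 3.3, and then let $L$, $K'$ and $K$ tend to infinity, in this order.

On $\{\zeta<K\}$, declare the stopped spike near $-L$ to be part of the background. The defect becomes $O(1/L)$, the parameter $y$ changes by $O(1/L)$, and $n_-$ increases by one. By the induction hypothesis, the stopped value tends to the integrand in (3.6). On $\{\zeta=\infty\}$ it tends to $1$, by Lemma 3.7 and (3.5). The probability of $\{K\le\zeta<\infty\}$ tends to zero.

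This proves (3.6). Lemma 3.5 gives convergence in rank $0$, which completes the induction.

**Boundary values.** Spikes that tend to $\pm\infty$ can be declared part of the background. The defect still tends to zero, and each spike tending to $-\infty$ increases $n_-$ by one. This proves part 1.

The function $f_j$ is nondecreasing in $y$, and it tends to $1$ as $y\to\infty$ by (3.5). By part 1 and Lemma 2.4, it is bounded by the function of rank $0$. By Example 3.2, the latter is the limiting distribution function of the $j$-th largest eigenvalue of the unperturbed β-Hermite ensemble, which tends to $0$ as $y\to-\infty$ [24].

**Uniqueness.** By Lemma 3.3, part 1 and (3.5), $f_j$ has the properties in part 2. The difference of two such functions is a bounded martingale along the flow with all spikes active. On $\{\zeta<\infty\}$ it tends to zero along the times $\sigma_L$, by continuity on the extended domain. On $\{\zeta=\infty\}$ it tends to zero along the times $\eta_K$, by Lemma 3.7. So it vanishes. The same argument, applied to $f_1$ itself, gives $f_1=\mathbb P(\zeta=\infty)$.

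**The equations.** Off the diagonals, (1.1) is locally uniformly parabolic with smooth coefficients. On a small cylinder, a continuous harmonic function coincides with the classical solution having the same boundary values, so it is smooth. Harmonicity for the flow with $\mathcal A=\{\rho\}$ then gives the $\rho$-th equation of part 3. ∎

### 3.2 The cusp

For $1\le j\le r$, let $W=W_j$ be the only active spike. The limit flow reads
$$
\begin{gathered}
dW=\frac2{\sqrt\beta}\,dB+\Big(y+\tau W-W^3+\sum_{\rho\ne j}\frac1{W-W_\rho}\Big)ds,\\
dy=W\,ds,\qquad d\tau=2\,ds,\qquad dW_\rho=\frac{ds}{W_\rho-W}\quad(\rho\ne j).
\end{gathered} \tag{3.7}
$$

**Theorem 3.8.** *Let β > 0. At the cusp, $F_j$ converges for every $j\in\mathbb Z$ and every rank $r\ge0$. The limit $f_j(w;y,\tau)$ is a continuous distribution function in $y$. For $1\le j\le r$, the solution of (3.7) started from $(w,y,\tau)$ almost surely satisfies $W\to+\infty$ or $W\to-\infty$, and*
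$$
f_j(w;y,\tau)=\mathbb P\big(W(s)\to+\infty\big). \tag{3.8}
$$
*The remaining laws are determined by*
$$
f_j(w;y,\tau)=\lim_{L\to\infty}f_j(w,L;y,\tau),\qquad f_j(w;y,\tau)=1-f_{r+1-j}(-w;-y,\tau), \tag{3.9}
$$
*where $-w$ is arranged in increasing order.*

The proof uses the sets
$$
\Omega^+=\{W\ge7,\ y\ge-4\tau\},\qquad \Omega^-=\{W\le-7,\ y\le4\tau\}.
$$

**Lemma 3.9.** *Almost surely, for one of the two signs, $W\to\pm\infty$ and the flow (3.7) lies in $\Omega^\pm$ at all large times.*

*Proof.* We first show that $\Omega^+\cup\Omega^-$ is visited at arbitrarily large times. For $\tau>0$ put $u=-y/\tau$, so that
$$
du=-\frac{W+2u}{\tau}\,ds .
$$
Suppose that both sets are avoided after some time. Whenever $u\ge4$ we then have $W>-7$, and so $du/ds\le-1/\tau$. Since $\int ds/\tau=\infty$, eventually $u\le4$. Likewise $u\ge-4$, and therefore $|W|<7$, at all large times.

The passive spikes are monotone, and they are $O(\sqrt s)$ because $W$ is bounded. Moreover
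$$
d(W-u)=\sqrt{2/\theta}\,dB+\big(\tau(W-u)+O(1)\big)ds-\sum_{\rho\ne j}dW_\rho .
$$
In Itô's formula for $(W-u)^2$, the martingale and the passive spikes contribute $o(s)$. The remaining drift is at least
$$
2/\theta+2\tau(W-u)^2-C|W-u|,
$$
which exceeds $1/\theta$ for large $\tau$. This contradicts the boundedness of $W-u$.

By the Borel–Cantelli lemma, $\sqrt{2/\theta}\,B$ oscillates by at most $1/4$ on $[\sqrt k,\sqrt{k+1}]$ for all large $k$. Hence, if $s_1$ is large and the drift of $W$ at each time $s\in[s_1,s_2]$ is at least $s$, then
$$
W(s_2)-W(s_1)\ge\frac{s_2^2-s_1^2}4-\frac12. \tag{3.10}
$$

Suppose that the flow is in $\Omega^+$ at a sufficiently large time. As long as $W\ge5$, the quantity $y+4\tau$ increases and the upper spikes stay above $7$. The lower spikes push $W$ up. So on $\{5\le W\le6\}$ the drift is at least $\tau-C\ge s$. By (3.10), $W$ cannot cross this interval downwards, and $W\ge5$ forever.

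The upper spikes then tend to $+\infty$, since their velocities are at least $1/(W_\rho-5)$. Thus, for each $M$, the drift on $\{5\le W\le M\}$ is eventually at least $s$. By (3.10), $W$ reaches $M$ and afterwards stays above $M-1$. Hence $W\to+\infty$, and the flow eventually remains in $\Omega^+$. The case of $\Omega^-$ is symmetric. ∎

*Proof of Theorem 3.8.* Let $1\le j\le r$. Suppose first that the limiting parameters lie in $\Omega^+$, with $\tau$ large. Delete the $j-1$ lower spikes and apply Lemma 2.5 at $z=5$. In the limit, $V_b(5)$ and $V_b'(5)$ are at least $\tau-C$, and the two power sums are bounded. Together with Lemma 2.4 and the reflection $\lambda\mapsto-\lambda$, this gives
$$
\liminf F_j\ge1-C/\tau\ \text{ on }\Omega^+,\qquad \limsup F_j\le C/\tau\ \text{ on }\Omega^- . \tag{3.11}
$$

For arbitrary initial parameters, stop the martingale $F_j$ at a large fixed time $s$. Lemma 3.3, Fatou's lemma and (3.11) give
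$$
\mathbb P\big(p(s)\in\Omega^+\big)-\frac C{\tau+2s}\le\liminf F_j\le\limsup F_j\le1-\mathbb P\big(p(s)\in\Omega^-\big)+\frac C{\tau+2s}.
$$
By Lemma 3.9, both bounds tend to $\mathbb P(W\to+\infty)$ as $s\to\infty$. This proves (3.8).

For $j>r$, start from rank $j$ and apply Lemma 3.5 repeatedly. Reflection then covers $j\le0$. These two steps also give (3.9).

Each $f_j$ is continuous and nondecreasing in $y$. By (3.9), it remains only to show that $f_j\to0$ as $y\to-\infty$. Take first $j=r\ge1$. Fix a large $K$, a time $s_1$ with $\tau+2s_1\ge K$, and the Brownian path.

While $y(s)\le0$ and $s\le s_1+1$, the drift is negative for all large $W$. So $W\le M$, with $M$ independent of the initial value $y$. For $-y$ large it follows that $y(s)\le y+M(s_1+1)<0$ on the whole interval.

If $W>-7$ throughout $[s_1,s_1+1]$, each passive spike travels at most $M+9$ during that time. The increment of $W$ is then at most $y+O(1)$, which is impossible for $-y$ large. So, with probability tending to one, the flow visits $\Omega^-$ during $[s_1,s_1+1]$. Harmonicity and (3.11) give $\limsup_{y\to-\infty}f_r\le C/K$, and $K$ is arbitrary.

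By Dini's theorem this convergence is locally uniform in $(w,\tau)$. Inequality (3.3), in which $L_0$ is uniform as $y\to-\infty$, extends it inductively to all $j>r$. The other cases follow from $f_j\le f_{j+1}$. ∎

## 4 Conclusions

Theorem 3.6 answers the question of [7] in the Gaussian setting: for every β > 0 and every rank, the solutions of the Bloemendal–Virág problem are the limiting eigenvalue laws of the ensemble with a source. It also refines (1.1) to $r$ separate equations. Theorem 3.8 describes the cusp by a diffusion driven by one Brownian motion. Like the diffusion and the PDE in [7], both theorems concern the law of each eigenvalue separately. We have not treated joint laws.

Several ingredients have precedents. System (2.3) is a Gaussian analogue of Muirhead's equations [21] for hypergeometric functions of a matrix argument, which govern the largest Wishart eigenvalue. With one active index, (2.4) is, after a linear change of time, the driving process of $\mathrm{SLE}_{8/\beta}(2,\dots,2)$ with an added linear drift. The relation between such processes and Calogero operators is due to Cardy [9], and the corresponding systems of equations were studied by Dubédat [16]. Identifying a passage probability with a bounded solution of such an equation follows Schramm [27]. The proof of Lemma 2.5 uses the method of characteristics for Dyson Brownian motion, as in [1].

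The soft edge also has a description by a random operator [24], from which its diffusion is derived. We do not know whether (3.7) arises from an operator in a similar way.

## A Proofs

### A.1 Proof of Lemma 2.4

By scaling we take $T=1$. Given real points $\mu_i$ and a number $c$, put
$$
P(x)=\prod_i(x-\mu_i),\qquad Y(x)=x-c-g-\frac1\theta\sum_i\frac{\gamma_i}{x-\mu_i},
$$
where $g\sim N(0,1/\theta)$ and $\gamma_i\sim\mathrm{Gamma}(\theta)$ are independent. The function $Y$ increases between its poles. So the zeros of the polynomial $PY$ are real, interlace with the $\mu_i$, and are nondecreasing in $c$.

It therefore suffices to show that $n$ such steps, starting from the empty set and using $c=b_1,\dots,b_n$ in any order, produce the ensemble with source $b$. We compare averages of the products
$$
\Pi(x;\mu)=\prod_{j=1}^k\prod_i(x_j-\mu_i),
$$
which are the integrands used in [20].

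Let $D_j'$ be the Dunkl operators in $x$ with parameter $1/\theta$. Apply the identities
$$
\mathbb E[g\Phi]=\theta^{-1}\mathbb E\,\partial_g\Phi,\qquad \mathbb E[(\gamma_i-\theta)\Phi]=\mathbb E[\gamma_i\partial_{\gamma_i}\Phi]
$$
to $\Phi=\prod_{j<m}Y(x_j)$. They give
$$
\mathbb E[Y(x_m)\Phi]=\Big(x_m-c-\frac{P'(x_m)}{P(x_m)}\Big)\mathbb E\Phi+\frac1\theta\sum_{j<m}\mathbb E\Big[\frac{Y(x_m)-Y(x_j)}{x_m-x_j}\,\frac\Phi{Y(x_j)}\Big].
$$
Equivalently, $\Pi\,\mathbb E[Y(x_m)\Phi]=(x_m-c-D_m')(\Pi\,\mathbb E\Phi)$. One step thus acts on $\mathbb E\,\Pi$ by the operator $\prod_j(x_j-D_j'-c)$.

Put $\mathcal L'=\frac12\sum_j(D_j')^2$. The identity $[\mathcal L',x_j]=D_j'$ gives $x_j-D_j'=e^{-\mathcal L'}x_je^{\mathcal L'}$ on polynomials. After $n$ steps we obtain
$$
\mathbb E\,\Pi=e^{-\mathcal L'}\Pi(x;b).
$$

On the other hand, if $\mathcal L$ is the generator of (2.1), partial fractions give
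$$
\frac{\mathcal L\Pi}\Pi=\frac1{2\theta}\sum_i\sum_{j\ne j'}\frac1{(x_j-\lambda_i)(x_{j'}-\lambda_i)}-\frac12\sum_j\sum_{i\ne l}\frac1{(x_j-\lambda_i)(x_j-\lambda_l)}=-\frac{\mathcal L'\Pi}\Pi .
$$
So the ensemble has the same averages of $\Pi$; this is the duality of [14]. As $k$ varies, the coefficients of $\Pi$ span all symmetric polynomials in $\lambda$. Both laws have Gaussian tails, so they coincide. ∎

### A.2 Proof of Lemma 2.5

Here $s\in[0,T]$ is the time of (2.1). Put $\kappa=1/\theta-1$ and $G(x)=\sum_i(x-\lambda_i(s))^{-1}$. By Itô's formula,
$$
dG=\Big(-GG'+\frac\kappa2G''\Big)ds+\theta^{-1/2}\sum_i\frac{dB_i}{(x-\lambda_i)^2}.
$$
Let $dz_s=G(z_s)\,ds$ with $z_0=z$, until $z_s$ meets an eigenvalue. Put $m_p=\sum_i(z_s-\lambda_i)^{-p}$. Comparing Taylor coefficients at $z_s$, we find
$$
\begin{aligned}
dm_1&=\kappa m_3\,ds+dM_1, & dm_2&=(m_2^2+3\kappa m_4)\,ds+dM_2,\\
dm_3&=(3m_2m_3+6\kappa m_5)\,ds+dM_3,\quad & dm_4&=(4m_2m_4+2m_3^2+10\kappa m_6)\,ds+dM_4 .
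\end{aligned}
$$
The $M_p$ are local martingales with $d\langle M_p\rangle=p^2\theta^{-1}m_{2p+2}\,ds$.

Introduce
$$
R=\exp\Big(-\int_0^sm_2\Big),\qquad du=R^{-2}ds,\qquad h=\frac{T-s}{TR},
$$
with $u(0)=0$, and
$$
Z_1=\frac{z_s-t+(T-s)m_1}T,\qquad Z_2=\frac{R\,(1-(T-s)m_2)}T,\qquad Z_3=R^3m_3,\qquad Z_4=R^4m_4 .
$$
Initially $Z_1=V_b(z)$, $Z_2=V_b'(z)$, $|Z_3|\le C$, $Z_4\le C$ and $h=1$. The equations become $dh=-Z_2\,du$ and
$$
\begin{aligned}
dZ_1&=h\,(\kappa Z_3\,du+R\,dM_1), & dZ_2&=-h\,(3\kappa Z_4\,du+R^2dM_2),\\
dZ_3&=6\kappa R^5m_5\,du+R^3dM_3,\quad & dZ_4&=(2Z_3^2+10\kappa R^6m_6)\,du+R^4dM_4 .
\end{aligned}
$$

Stop at time $T$, or earlier if some $Z_p$ has moved by $1$. Until then $Z_2\ge K-1$. Hence $0\le h\le1$ and $u\le1/(K-1)$. Also $R\ge TZ_2\ge T$, so $m_4$ stays bounded and $z_s$ meets no eigenvalue.

For $p\ge4$ we have $R^p|m_p|\le Z_4^{p/4}$. The drift and the quadratic variation of each $Z_p$ are therefore bounded by a constant times $du$, where the constant depends only on $C$ and β. By Chebyshev's inequality, the probability that some $Z_p$ moves by $1$ is at most $C'/K$.

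On the complementary event we reach time $T$ with $\lambda_k<z_T<\lambda_{k+1}$. When $|V_b(z)|\ge2$, the quantity $z_T-t=TZ_1(T)$ has the sign of $V_b(z)$. Both assertions follow. ∎

## References

[1] Adhikari A., Huang J., Dyson Brownian motion for general β and potential at the edge, *Probab. Theory Related Fields* **178** (2020).

[2] Adler M., van Moerbeke P., PDEs for the Gaussian ensemble with external source and the Pearcey distribution, *Comm. Pure Appl. Math.* **60** (2007).

[3] Baik J., Ben Arous G., Péché S., Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices, *Ann. Probab.* **33** (2005).

[4] Baker T.H., Forrester P.J., The Calogero–Sutherland model and generalized classical polynomials, *Comm. Math. Phys.* **188** (1997).

[5] Bleher P.M., Kuijlaars A.B.J., Large n limit of Gaussian random matrices with external source, Part III: Double scaling limit, *Comm. Math. Phys.* **270** (2007).

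[6] Bloemendal A., Virág B., Limits of spiked random matrices I, *Probab. Theory Related Fields* **156** (2013), arXiv:1011.1877.

[7] Bloemendal A., Virág B., Limits of spiked random matrices II, *Ann. Probab.* **44** (2016), arXiv:1109.3704.

[8] Brézin E., Hikami S., Universal singularity at the closure of a gap in a random matrix theory, *Phys. Rev. E* **57** (1998).

[9] Cardy J., Stochastic Loewner evolution and Dyson's circular ensembles, *J. Phys. A* **36** (2003).

[10] Cépa E., Équations différentielles stochastiques multivoques, in Séminaire de Probabilités XXIX, *Lecture Notes in Math.* **1613**, Springer, 1995.

[11] Cépa E., Lépingle D., Diffusing particles with electrostatic repulsion, *Probab. Theory Related Fields* **107** (1997).

[12] Cipolloni G., Erdős L., Krüger T., Schröder D., Cusp universality for random matrices II: The real symmetric case, *Pure Appl. Anal.* **1** (2019), arXiv:1811.04055.

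[13] Demni N., Radial Dunkl processes: existence, uniqueness and hitting time, *C. R. Math. Acad. Sci. Paris* **347** (2009).

[14] Desrosiers P., Duality in random matrix ensembles for all β, *Nuclear Phys. B* **817** (2009).

[15] Desrosiers P., Liu D.-Z., Scaling limits of correlations of characteristic polynomials for the Gaussian β-ensemble with external source, arXiv:1306.4058.

[16] Dubédat J., Commutation relations for Schramm–Loewner evolutions, *Comm. Pure Appl. Math.* **60** (2007).

[17] Forrester P.J., The averaged characteristic polynomial for the Gaussian and chiral Gaussian ensembles with a source, *J. Phys. A* **46** (2013), arXiv:1203.5838.

[18] Killip R., Stoiciu M., Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles, *Duke Math. J.* **146** (2009).

[19] Landon B., Stojimirovic T., Multilevel limits of spiked random matrix corners processes, arXiv:2608.01531.

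[20] Mobasheramini F., Bertola M., Quantization of Calogero–Painlevé system and multi-particle quantum Painlevé equations II–VI, *SIGMA* **17** (2021), 081, arXiv:2103.09681.

[21] Muirhead R.J., Systems of partial differential equations for hypergeometric functions of matrix argument, *Ann. Math. Statist.* **41** (1970).

[22] Nagoya H., Hypergeometric solutions to Schrödinger equations for the quantum Painlevé equations, *J. Math. Phys.* **52** (2011).

[23] Péché S., The largest eigenvalue of small rank perturbations of Hermitian random matrices, *Probab. Theory Related Fields* **134** (2006).

[24] Ramírez J.A., Rider B., Virág B., Beta ensembles, stochastic Airy spectrum, and a diffusion, *J. Amer. Math. Soc.* **24** (2011).

[25] Rösler M., Dunkl operators: theory and applications, in Orthogonal Polynomials and Special Functions, *Lecture Notes in Math.* **1817**, Springer, 2003.

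[26] Rumanov I., Beta ensembles, quantum Painlevé equations and isomonodromy systems, arXiv:1408.3847.

[27] Schramm O., A percolation formula, *Electron. Comm. Probab.* **6** (2001).

[28] Tracy C.A., Widom H., The Pearcey process, *Comm. Math. Phys.* **263** (2006).

[29] Valkó B., Virág B., Continuum limits of random matrices and the Brownian carousel, *Invent. Math.* **177** (2009).
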